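\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\dd}{\mathrm{d}}

\title{Non-existence of strong solutions for one-dimensional SDEs\\ with local time drifts and hidden random drifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study one-dimensional SDEs with additive Brownian noise whose random drift is generated by the solution. We prove that
\[
X_t=B_t+\int_0^tL_s\,\dd s,
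\]
where $L$ is the local time of $X$ at zero, has no strong solution, although its weak solution is unique and equivalent in law to Brownian motion. Two solutions that are independent given $B$ separate at the exact rate $t^{5/2}$. This is a case of a general theorem on drifts that depend on an integral $\int h(X)\,\dd X$ with singular $h$. As a consequence, the innovations conjecture of nonlinear filtering is false for strongly well-posed, time-homogeneous diffusion models, even when the hidden signal is a single coin toss. The conjecture is true if the random part of the drift has a spatial derivative dominated by an $L^2_{\rm loc}$ function, and this order of smoothness cannot be lowered.
\end{abstract}

\noindent\textbf{AMS classification:} 60H10, 60J55, 60G35, 93E11.\\
\textbf{Keywords:} strong solution, random drift, local time, innovations problem, excursion theory.

\section{Introduction}

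This paper asks whether the solution of
\begin{equation}\label{eq:intro}
\dd X_t=b(t,X_t,\omega)\,\dd t+\dd B_t
\end{equation}
is a function of $B$ when the randomness of the drift is produced by the solution itself. The simplest instance of our main result concerns
\begin{equation}\label{eq:simple}
X_t=B_t+\int_0^tL_s\,\dd s,
\end{equation}
where $L$ is the local time of $X$ at zero. This equation is weakly well posed, and it has no strong solution.

For bounded measurable drifts that do not depend on $\omega$, strong solutions exist by the theorems of Zvonkin \cite{Zv} and Veretennikov \cite{Ve}. Menoukeu-Pamen and Tangpi \cite{MT} treated random drifts of the form
\begin{equation}\label{eq:split}
b(t,x,\omega)=b_1(t,x)+b_2(t,x,\omega),
\end{equation}
where $b_1$ is measurable and $b_2$ is a given Malliavin differentiable functional of the noise, regular in $x$. Stochastic integrals are among their examples. In filtering and control, however, the random part is typically a conditional mean or a feedback, and hence a functional of $X$.

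Tsirelson \cite{Ts} showed that such a drift can destroy strong solvability. His drift is built from fractional parts of difference quotients along a sequence of times decreasing to zero, and his equation is strongly solvable from every positive time. Other examples without strong solutions use a rough diffusion coefficient (Barlow \cite{Ba}) or an unbounded time-dependent drift in the plane (Hess-Childs and Rowan \cite{HR}). In contrast, \eqref{eq:simple} is autonomous, the pair $(X,L)$ is Markov, and the drift is continuous in time and does not depend on the position. If a reflection at zero is added, one obtains the inert drift model of Knight \cite{Kn}, which can be solved path by path \cite{Wh}.

Our main application is to random drifts that are hidden from the observer. Let $\theta$ be a random element independent of a Brownian motion $W$, and suppose that one observes
\begin{equation}\label{eq:obs}
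\dd X_t=b(t,X_t,\theta)\,\dd t+\dd W_t,\qquad X_0=0.
\end{equation}
The innovation process
\begin{equation}\label{eq:innov}
B_t=X_t-\int_0^tE\big[b(s,X_s,\theta)\,\big|\,\F^X_s\big]\,\dd s
\end{equation}
is an $(\F^X_t)$-Brownian motion \cite{FKK}. The innovations conjecture, which goes back to Frost and Kailath \cite{FK}, asserts that $\F^B_t=\F^X_t$ for all $t$. It holds for square integrable $b$ that do not depend on $x$ (Allinger and Mitter \cite{AM}). It also holds for diffusion models under smoothness and nondegeneracy assumptions (Krylov \cite{Kr}, Heunis and Lucic \cite{HL}); see the survey \cite{He}.

Bene\v{s} \cite{Be} observed that Tsirelson's drift refutes the conjecture for general causal signals. In that case the observation equation itself has no strong solution. To our knowledge, no counterexample was known among strongly well-posed diffusion models. We show that
\[
\dd X_t=\theta\sgn(X_t)\,\dd t+\dd W_t,\qquad P(\theta=1)=P(\theta=-1)=\tfrac12,
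\]
is one. On the other hand, we prove the conjecture for drifts of the form \eqref{eq:split}, in which the irregular part is not random.

The mechanism is as follows. If two solutions of \eqref{eq:simple} with the same noise differ by $Z$, then $\dot Z$ is the difference of their local times, which fluctuates like $|Z|^{1/2}$. This suggests a Peano phenomenon but does not prove it. In the Yamada--Watanabe theorem \cite{YW}, fluctuations of the same size are harmless because the difference is absorbed at zero. Here, on the local time scale, $Z$ makes one jump for each excursion of $X$, and these jumps overshoot zero. We quantify this by an explicit Lyapunov function for a scaling limit of the two solutions, and then iterate over scales.

The use of the two-point motion to detect non-uniqueness is classical, see \cite{Ba,LR}, and separation scale by scale is also the strategy of \cite{HR}. A continuous relative of our limiting system, $\dd Z=V\dd t$, $\dd V=|Z|^\gamma\dd B$, was studied in \cite{GL}.

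\subsection{Probabilistic setting}

Time runs over $[0,T)$ with $T\le\infty$, and filtrations satisfy the usual conditions. Local time is the occupation density, so that $\dd|X|=\sgn(X)\,\dd X+\dd L$. A solution is \emph{strong} if it is adapted to the filtration of $B$.

Given a weak solution, sample $B$ and then two independent copies $X,X'$ from the conditional law of the solution given $B$. We call them \emph{twins}. They are solutions driven by $B$ in a common filtration \cite[Section 5.3.D]{KS}. They coincide on $[0,t]$ if and only if $X|_{[0,t]}$ is a measurable function of $B$.

Nonnegative random variables $\zeta_t$ are of \emph{exact order} $t^\gamma$ if
\[
\lim_{R\to\infty}\limsup_{t\downarrow0}P\big(t^{-\gamma}\zeta_t\notin[1/R,R]\big)=0 .
\]

\subsection{Main results}

We consider the system
\begin{equation}\label{eq:sys}
\dd X_t=F(t,X_t,Y_t)\,\dd t+\dd B_t,\qquad
\dd Y_t=h(X_t)\,\dd X_t+g(t,X_t,Y_t)\,\dd t .
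\end{equation}
The second equation defines $Y$ as a functional of the past of $X$, so the first is of the form \eqref{eq:intro}. We use the following conditions, the last two at a given point $(t_0,0,y_0)$.
\begin{itemize}
\item[(A1)] The function $h$ is bounded and Borel. The functions $F,g$ are Borel, of linear growth in $(x,y)$ uniformly in $t$, and locally Lipschitz in $y$, locally uniformly in $(t,x)$.
\item[(A2)] There are $\alpha\in[0,\frac12)$ and $\kappa\ne0$ such that, with $h_0(x)=\kappa\sgn(x)|x|^\alpha$, the function $h-h_0$ is Lipschitz near $0$, and near $(t_0,0,y_0)$
\[
|F(t,x,y)-F(t,x',y)|+|g(t,x,y)-g(t,x',y)|\le C\big(|x-x'|+|h_0(x)-h_0(x')|\big).
\]
\item[(A3)] Near $(t_0,0,y_0)$ the derivative $\partial_yF$ exists. It tends to $c_\pm$ as $(t,x,y)\to(t_0,0\pm,y_0)$, and $(c_+,c_-)\neq(0,0)$.
\end{itemize}
Values of the coefficients at $x=0$ play no role. The case $\alpha=0$ is that of a jump.

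\begin{theorem}\label{thm:main}
Under \textup{(A1)}, the system \eqref{eq:sys} has a weak solution, the law of $(X,Y,B)$ is unique, and the law of $X$ is locally equivalent to Wiener measure. Assume also \textup{(A2)} and \textup{(A3)}, and let $X,X'$ be twins started from $(0,y_0)$ at time $t_0$. Then
\[
\sup_{s\le t}|X_{t_0+s}-X'_{t_0+s}|\quad\text{is of exact order}\quad t^{5/(2-4\alpha)}.
\]
In particular, the twins almost surely separate at once, pathwise uniqueness fails, and there is no strong solution on any interval $[t_0,t_0+t]$.
\end{theorem}

The proof occupies Section \ref{sec:main}, where we also deduce the result for local time.

\begin{theorem}\label{thm:local}
Let $f=f_+1_{\{x>0\}}+f_-1_{\{x\le0\}}$, where $f_\pm(t,x,\ell)$ are $C^1$ on $[0,T)\times\R^2$ and of linear growth in $(x,\ell)$ uniformly in $t$. Then
\begin{equation}\label{eq:local}
\dd X_t=f(t,X_t,L_t)\,\dd t+\dd B_t,\qquad X_0=0,
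\end{equation}
is weakly well posed. If $\partial_\ell f_+(t,0,\ell)\ne0$ or $\partial_\ell f_-(t,0,\ell)\ne0$ for some $t<T$ and $\ell\ge0$, it has no strong solution on $[0,T)$. If this happens at $t=\ell=0$, then for twins $\sup_{s\le t}|X_s-X'_s|$ is of exact order $t^{5/2}$.
\end{theorem}

\begin{example}
For $f\in C^1(\R)$ of linear growth, the equation $\dd X=f(L)\,\dd t+\dd B$ has a strong solution if and only if $f$ is constant on $[0,\infty)$. This covers \eqref{eq:simple} as well as bounded drifts such as $\arctan L$.
\end{example}

We turn to the filtering model \eqref{eq:obs}--\eqref{eq:innov}. In all cases below the drift is, given $\theta$, bounded on bounded time intervals. Hence \eqref{eq:obs} is strongly well posed by \cite{Zv}.

\begin{theorem}\label{thm:fail}
In each of the following cases $\F^B_t\ne\F^X_t$ for every $t>0$.
\begin{itemize}
\item[(i)] $\theta$ takes the values $0$ and $1$, both with positive probability, and $b=a_\theta(x)$. Here $a_0,a_1$ are bounded and Lipschitz between finitely many points, and $a_1-a_0$ has a jump.
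\item[(ii)] $\theta$ is as in \textup{(i)} and $b=\theta\big(1+\sgn(x)(|x|\wedge1)^\alpha\big)$ with $0<\alpha<\frac12$.
\item[(iii)] $\theta$ is a Brownian motion with standard normal initial value and $b=\theta_t\sgn(x)$.
\end{itemize}
\end{theorem}

In (iii) the pair $(\theta,X)$ is a planar diffusion whose diffusion matrix is the identity. Thus nondegeneracy cannot replace smoothness in the innovations problem, as it does in the theorems of Zvonkin and Veretennikov.

\begin{theorem}\label{thm:hold}
Let $\theta$ take values in a standard Borel space and let $b=b_1(t,x)+b_2(t,x,\theta)$ with $b_1,b_2$ bounded and Borel. Suppose that there is a nonnegative $\chi\in L^2_{\rm loc}(\R)$ with
\[
|b_2(t,x,\theta)-b_2(t,x',\theta)|\le\int_x^{x'}\chi(u)\,\dd u\qquad\text{for all }t,\ \theta\text{ and }x<x'.
\]
Then $\F^B_t=\F^X_t$ for all $t$.
\end{theorem}

Consequently, for two piecewise Lipschitz drifts $a_0,a_1$, the conjecture holds if and only if $a_1-a_0$ has no jump. For the drift in (ii) it holds when $\alpha>\frac12$. That drift lies in $H^s_{\rm loc}$ for $s<\alpha+\frac12$, so the one derivative required in Theorem \ref{thm:hold} cannot be replaced by $s<1$ derivatives.

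Finally, Theorem \ref{thm:local} yields simple control problems without an optimal control.

\begin{corollary}\label{cor:control}
Let $\psi\in C_b^\infty(\R)$ be nonconstant on $[0,\infty)$. For $u$ progressively measurable with respect to $(\F^B_t)$, let $L^u$ be the local time at zero of $B+\int_0^\cdot u_s\,\dd s$. Then the infimum of
\[
J(u)=E\Big[\frac12\int_0^1u_s^2\,\dd s+\psi(L^u_1)\Big]
\]
over square integrable $u$ is not attained.
\end{corollary}

Theorems \ref{thm:fail} and \ref{thm:hold} are proved in Section \ref{sec:innov}, and Corollary \ref{cor:control} in Section \ref{sec:control}. The appendix contains two lemmas on Brownian occupation times.

\section{Non-existence of strong solutions}\label{sec:main}

\subsection{Some notation}

We take $t_0=y_0=0$ and write $\xi^*_t=\sup_{s\le t}|\xi_s|$ for any process $\xi$. Constants $C$ depend only on the coefficients unless stated otherwise. Put
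\[
\beta=1+2\alpha,\qquad m=\frac5{2-\beta},\qquad n=m-2,\qquad q=\frac mn .
\]
Then
\begin{equation}\label{eq:exp}
n\ge3,\qquad q>1,\qquad 2n=\beta m+1,\qquad q(2\beta+1)=5,
\end{equation}
and the exponent in Theorem \ref{thm:main} is $m/2$. Let $c(x)=c_+1_{\{x>0\}}+c_-1_{\{x\le0\}}$ and $\Gamma(u,z)=(h_0(u)-h_0(u-z))^2$. Since $\alpha<\frac12$, scaling gives
\[
\int_\R\Gamma(u,z)\,\dd u=K|z|^\beta\qquad\text{with }0<K<\infty .
\]
At small scales, and in the clock given by local time, the difference of two solutions will be governed by the operator
\[
\A\phi(z,v)=\frac K2|z|^\beta\partial_v^2\phi(z,v)+\sum_\pm\int_0^\infty\big[\phi(z+c_\pm vs,v)-\phi(z,v)\big]\frac{\dd s}{2\sqrt{2\pi s^3}} .
\]
We measure its size by
\[
N(z,v)=\big(z^2+a^2|v|^{2q}\big)^{1/(2m)},
\]
where $a>0$ is fixed in Lemma \ref{lem:lyap}. The function $N$ is $C^2$ off the origin and satisfies $N(r^mz,r^nv)=rN(z,v)$.

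\subsection{Proof of Theorem \ref{thm:main}}

There are five steps. We first construct the weak solution and write equations for the difference of two solutions. In the second step we find a Lyapunov function for $\A$. The third step shows that, for the original system, this function increases on average over one time step adapted to the current distance. In the fourth we iterate, and obtain an escape estimate that is uniform in the initial distance. In the last step the initial distance tends to zero.

\paragraph{2.2.1. Weak solutions and localization.}

\begin{lemma}\label{lem:weak}
Under \textup{(A1)} the first assertion of Theorem \ref{thm:main} holds, and the law of $(X,Y,B)$ depends continuously on the initial value of $Y$.
\end{lemma}

\begin{proof}
Let $X$ be a Brownian motion. The second equation in \eqref{eq:sys} is an ordinary differential equation for $Y-\int h(X)\,\dd X$ and has a unique solution. By Gronwall's lemma,
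\[
Y^*_t\le C_t\Big(1+X^*_t+\big({\textstyle\int} h(X)\,\dd X\big)^*_t\Big),
\]
and the right side has Gaussian tails. So Novikov's condition for $F(\cdot,X,Y)$ holds on sufficiently short subintervals of $[0,t]$. Girsanov's theorem now gives existence, uniqueness in law and equivalence, as in \cite[Corollary 3.5.14, Propositions 5.3.6 and 5.3.10]{KS}.

The processes $Y$ and $B=X-X_0-\int F\,\dd t$ and the Girsanov density depend continuously on $Y_0$ in probability. The density does so in $L^1$ by Scheff\'e's lemma.
\end{proof}

The joint law of $B$ and of the solution stopped on leaving a box around the origin depends only on the coefficients in that box. As the theorem concerns $t\downarrow0$, we may compose the coefficients with the projection of $(x,y)$ onto a small square, and set $F=g=0$ after a small time. From now on $F$ and $g$ are therefore defined for all $t\ge0$, bounded and Lipschitz in $y$, and the bounds in (A2) hold everywhere.

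A \emph{pair} consists of two solutions $(X,Y)$ and $(X',Y')$ with the same $B$ and the same filtration, possibly with different initial values. We realize pairs on the canonical space, so that conditioning on the past at a stopping time gives a pair again. Let $Q$ be the Girsanov measure under which $X$ is a Brownian motion. Then
\begin{equation}\label{eq:PQ}
P(A)\le C\,Q(A)^{1/2}\qquad\text{for every event }A.
\end{equation}
Until the end of the proof, $E$ denotes expectation under $Q$. Put
\[
Z=X-X',\qquad V=Y-Y',\qquad \Delta=|Z|+|h_0(X)-h_0(X-Z)| .
\]
Since $\dd X'=\dd X-\dd Z$, we have
\begin{equation}\label{eq:diff}
\dd Z=\big(c_tV+O(\Delta)\big)\,\dd t,\qquad
\dd V=\big(h(X)-h(X')\big)\,\dd X+O(|V|+\Delta)\,\dd t ,
\end{equation}
and $|h(X)-h(X')|\le C\Delta$. Here $c_t=(F(t,X,Y)-F(t,X,Y'))/V$ if $V\ne0$, and $c_t=c(X_t)$ otherwise. This process is bounded. By (A3), $c_t-c(X_t)$ is small whenever $(t,X_t,Y_t,Y'_t)$ is close to zero.

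\paragraph{2.2.2. A Lyapunov function.}

\begin{lemma}\label{lem:lyap}
There are $a,\eta>0$ such that $\phi=\log N+\eta v^2N^{-2n}$ satisfies $\A\phi>0$ on $\R^2\setminus\{0\}$. The function $\phi-\log N$ is bounded and $\phi(r^mz,r^nv)=\phi(z,v)+\log r$. The integrals in $\A\phi$ converge absolutely, with bounds that are uniform on compact subsets of $\R^2\setminus\{0\}$.
\end{lemma}

\begin{proof}
Let $e=a|v|^q$ and $w=z+ie$, so that $m\log N=\log|w|$. For $\zeta\in\mathbb C\setminus(-\infty,0)$, integration by parts gives
\[
\int_0^\infty\log(1+\zeta s)\,s^{-3/2}\,\dd s=2\pi\sqrt\zeta ,
\]
with principal branches. By scaling, $\int_0^\infty\big|\log|1+\zeta s|\big|s^{-3/2}\,\dd s\le C|\zeta|^{1/2}$ for all $\zeta\in\mathbb C$. Hence, for $v\neq0$,
\begin{equation}\label{eq:AlogN}
m\,\A\log N=\frac K2|z|^\beta\,\frac{qe^2\big((2q-1)z^2-e^2\big)}{v^2|w|^4}+\sqrt{\frac\pi2}\,\sum_\pm\operatorname{Re}\sqrt{\frac{c_\pm v}{w}} .
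\end{equation}
The second term is positive, because $w$ is not real and $(c_+,c_-)\ne(0,0)$. The first is nonnegative if $|z|\ge e$.

If $|z|<e$, then $\arg w\in(\pi/4,3\pi/4)$. The second term is then at least $C^{-1}(|v|/e)^{1/2}$ and the first at least $-Ce^\beta v^{-2}$, with $C$ independent of $a$. By \eqref{eq:exp},
\[
e^\beta v^{-2}=a^{\beta+1/2}(|v|/e)^{1/2}.
\]
We can therefore fix $a$ so small that \eqref{eq:AlogN} is positive for all $v\ne0$. As $q>1$, the function $\A\log N$ is continuous off the origin and vanishes on $\{v=0\}$.

The function $\phi_1=v^2N^{-2n}$ is bounded, invariant under the scaling, and $C^2$ off the origin. By dominated convergence $\A\phi_1$ is continuous off the origin, and $\A\phi_1(z,0)=K|z|^\beta N^{-2n}>0$. Since $\{N=1\}$ is compact, $\A\phi>0$ on this set for small $\eta$. By \eqref{eq:exp}, $\A\phi(r^mz,r^nv)=r^{-1}\A\phi(z,v)$, which gives positivity everywhere.
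\end{proof}

\paragraph{2.2.3. One step.}

Consider a pair started at a time $s$ from deterministic values with $X=0$ and $r:=N(Z,V)>0$. Counting time from $s$, define
\[
S=r^2\wedge\inf\{t:N(Z_t,V_t)\notin(r/2,2r)\},\qquad S^+=\inf\{t\ge S:X_t=0\}.
\]
The variable $\tau=S^+/r^2$ is at most the first zero after time $1$ of a Brownian motion. By the arcsine law,
\begin{equation}\label{eq:tau}
Q(\tau>u)\le u^{-1/2},\qquad\text{and so}\qquad E\big[(S^+)^{1/3}\big]\le Cr^{2/3}.
\end{equation}

\begin{lemma}\label{lem:step}
There are $\delta,p>0$ and $\lambda<1$ with the following property. If $s$, $|Y_0|$ and $r$ are at most $\delta$, then there is an event $G\in\F_{S^+}$ on which $(Z_{S^+},V_{S^+})\ne0$ and for which
\[
Q(G^c)\le Cr^{1/8},\qquad E\big[e^{-p\xi}1_G\big]\le\lambda,\qquad\text{where }\xi=\phi(Z_{S^+},V_{S^+})-\phi(Z_0,V_0).
\]
\end{lemma}

\begin{proof}
\emph{The last excursion.} Let $\zeta=r^{m-1/2}$ and $\sigma=S^+\wedge r^{7/4}\wedge\inf\{t\ge S:|Z_t|\ge\zeta\}$. Put
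\[
R_1=\int_S^\sigma\Delta_t\,\dd t,\qquad R_2=\sup_{S\le t\le\sigma}\Big|\int_S^t\big(h(X)-h(X')\big)\,\dd X\Big| .
\]
Lemma \ref{lem:occ}(a) gives $ER_1\le Cr^{m+3/8}\log(1/r)$. Lemma \ref{lem:occ}(c), applied at time $S$, and Doob's inequality give $ER_2\le Cr^{n+3/2}\log(1/r)$. Together with \eqref{eq:tau}, this shows that
\[
G=\{S^+\le r^{7/4},\ R_1\le r^{m+1/8},\ R_2\le r^{n+1}\}
\]
satisfies $Q(G^c)\le Cr^{1/8}$.

We have $|Z_S|\le Cr^m$ and $|V_S|\le Cr^n$. On $G$, therefore, \eqref{eq:diff} and Gronwall's lemma yield, for $S\le t\le\sigma$,
\begin{equation}\label{eq:last}
|V_t-V_S|\le Cr^{n+1},\qquad \Big|Z_t-Z_S-V_S\int_S^tc_u\,\dd u\Big|\le Cr^{m+1/8}.
\end{equation}
In particular $|Z_t|\le Cr^{m-1/4}<\zeta$ if $\delta$ is small. So $\sigma=S^+$ on $G$, and \eqref{eq:last} holds at $t=S^+$.

\emph{Exponential integrability.} We work on $G$, where $\tau\le r^{-1/4}$. Let $\epsilon_0$ be a small constant. If $|V_S|(1+\tau)\le\epsilon_0r^n$, then $N(Z_S,V_S)\ge r/2$ forces $|Z_S|\ge2^{-m-1}r^m$, and \eqref{eq:last} gives $|Z_{S^+}|\ge2^{-m-2}r^m$. Otherwise \eqref{eq:last} gives $|V_{S^+}|\ge\epsilon_0r^n/(2+2\tau)$. In both cases
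\[
C^{-1}(1+\tau)^{-1/n}\le r^{-1}N(Z_{S^+},V_{S^+})\le C(1+\tau)^{1/m},
\]
where the upper bound also comes from \eqref{eq:last}. Since $m>n\ge3$, it follows from \eqref{eq:tau} that
\begin{equation}\label{eq:expint}
E\big[e^{|\xi|}1_G\big]\le CE\big[(1+\tau)^{1/3}\big]\le C .
\end{equation}

\emph{Positive mean.} We claim that $E[\xi1_G]\ge c_0$ for some $c_0>0$, provided $\delta$ is small enough. If not, there is a sequence of pairs along which $s,Y_0,r\to0$ and $\limsup E[\xi1_G]\le0$. Suppressing the index, set
\[
x_t=r^{-1}X_{r^2t},\qquad z_t=r^{-m}Z_{(r^2t)\wedge S},\qquad v_t=r^{-n}V_{(r^2t)\wedge S},\qquad \varsigma=S/r^2\le1 .
\]
Thus $x$ is a Brownian motion, whose local time at zero we denote by $\ell$, and $\frac12\le N(z,v)\le2$. Write $o(1)$ for terms that tend to zero in probability, uniformly in time.

By Lemma \ref{lem:occ}(a), $E\int_0^S\Delta\,\dd t\le Cr^{m+1}\log(1/r)$. The Lipschitz function $h-h_0$ contributes to $v$ a martingale of variance $O(r^6)$. Hence \eqref{eq:diff} and (A3) give
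\begin{equation}\label{eq:resc}
z_t=z_0+\int_0^{t\wedge\varsigma}c(x_u)v_u\,\dd u+o(1),\qquad v_t=v_0+M_t+o(1),
\end{equation}
where $M$ is the martingale coming from $h_0$. In particular the processes $z$ are tight. By homogeneity of $h_0$ and \eqref{eq:exp}, with $\varepsilon=r^{m-1}$,
\[
\langle M\rangle_t=\int_0^{t\wedge\varsigma}\varepsilon^{-1}\Gamma(x_u/\varepsilon,z_u)\,\dd u=K\int_0^{t\wedge\varsigma}|z_u|^\beta\,\dd\ell_u+o(1).
\]
The second equality is Lemma \ref{lem:avg}. That lemma also gives $E|M_t-M_{t'}|^8\le C|t-t'|^2$.

Along a subsequence, $(x,\ell,z,v,\varsigma)$ therefore converges in law. We keep the same letters for the limit, and use the filtration generated by $(x_t,z_t,v_t,t\wedge\varsigma)$. Independence of future increments and the martingale properties pass to the limit, the latter by the moment bound. So $x$ is a Brownian motion in this filtration with local time $\ell$, the variable $\varsigma$ is a stopping time, $v$ is a continuous martingale, and
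\[
z_t=z_0+\int_0^{t\wedge\varsigma}c(x_u)v_u\,\dd u,\qquad \langle v\rangle_t=K\int_0^{t\wedge\varsigma}|z_u|^\beta\,\dd\ell_u .
\]
Moreover $N(z_0,v_0)=1$, and either $\varsigma=1$ or $N(z_\varsigma,v_\varsigma)\in\{\frac12,2\}$. Hence $\varsigma>0$ and $\ell_\varsigma>0$ almost surely.

The first zero $\tau$ of $x$ after $\varsigma$ converges jointly with these variables, because the limit path changes sign immediately after it. In the limit, continue $z$ on $[\varsigma,\tau]$ by $\dot z=c(x)v$, with $v$ constant. The path $(z,v)$ avoids the origin on $[0,\tau]$: on the last piece either $v\ne0$, or $z$ does not move. By \eqref{eq:last} and \eqref{eq:expint},
\[
E[\xi1_G]\longrightarrow E\big[\phi(z_\tau,v_\tau)-\phi(z_0,v_0)\big].
\]

We compute this limit by It\^o's formula. The martingale $v$ is constant on every excursion interval of $x$, since its bracket is. If an excursion starts at $t$ and has sign $\pm$ and length $l$, its contribution to $\int\partial_z\phi\,\dd z$ is thus
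\[
\phi(z_t+c_\pm v_tl,v_t)-\phi(z_t,v_t).
\]
Up to a Lebesgue null set, $[0,\tau]$ is the union of the excursion intervals that start at times $t\le\varsigma$. Under It\^o's measure, excursions of each sign have length intensity $(2\sqrt{2\pi l^3})^{-1}\dd l$. We apply the compensation formula \cite[Chapter XII, Section 2]{RY}, which is justified by the absolute convergence in Lemma \ref{lem:lyap}. As $\int_0^\varsigma\partial_v\phi\,\dd v$ has mean zero, we obtain
\[
E\big[\phi(z_\tau,v_\tau)-\phi(z_0,v_0)\big]=E\int_0^\varsigma\A\phi(z_t,v_t)\,\dd\ell_t>0 .
\]
This contradiction proves the claim.

Finally, $e^{-p\xi}\le1-p\xi+Cp^2e^{|\xi|}$ for $p\le\frac12$. By the claim and \eqref{eq:expint}, $E[e^{-p\xi}1_G]\le1-pc_0+Cp^2$, which is less than $1$ for small $p$.
\end{proof}

\paragraph{2.2.4. Escape from the diagonal.}

\begin{proposition}\label{prop:escape}
Consider a pair started at time $0$ from $(0,0)$ and $(0,y')$, where $y'\ne0$. For $\rho,t\in(0,\delta]$,
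\[
Q\Big(\sup_{s\le t}N(Z_s,V_s)<\rho\Big)\le C\big(\rho^{1/8}+(\rho^2/t)^{1/3}+t\big),
\]
with $C$ independent of $y'$.
\end{proposition}

\begin{proof}
Starting at $T_0=0$, repeat the step of Lemma \ref{lem:step}, conditionally on the past. This gives zeros $T_0<T_1<\cdots$ of $X$. Put $r_k=N(Z_{T_k},V_{T_k})$ and $U_k=e^{-p\phi(Z_{T_k},V_{T_k})}$, so that $C^{-1}r_k^{-p}\le U_k\le Cr_k^{-p}$. A step is \emph{bad} if its event $G$ fails. We stop at the first index $k^*$ for which
\[
r_k\ge\rho,\quad\text{or}\quad T_k>\delta,\quad\text{or}\quad |Y_{T_k}|>\delta,\quad\text{or the preceding step was bad.}
\]
By Lemma \ref{lem:step},
\[
E\big[U_{k+1}1_{\{k+1<k^*\}}\,\big|\,\F_{T_k}\big]\le\lambda U_k1_{\{k<k^*\}} .
\]
Since $U_k\ge C^{-1}\rho^{-p}$ for $k<k^*$, the index $k^*$ is finite almost surely.

Fix $u>0$, and let $k_u$ be the first $k<k^*$ with $r_k\in(u/2,u]$, or $\infty$ if there is none. By Markov's inequality,
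\[
Q(k_u+j<k^*,\ r_{k_u+j}\le u)\le Cu^p\lambda^j(u/2)^{-p}\le C\lambda^j .
\]
So the expected number of $k<k^*$ with $r_k\in(u/2,u]$ is bounded, uniformly in $u$ and $y'$. Summing over $u=\rho,\rho/2,\dots$ gives
\[
E\sum_{k<k^*}r_k^\gamma\le C_\gamma\rho^\gamma\qquad\text{for every }\gamma>0 .
\]
With $\gamma=\frac18$, the probability of a bad step is at most $C\rho^{1/8}$. With $\gamma=\frac23$ and \eqref{eq:tau}, we get $E[T_{k^*}^{1/3}]\le C\rho^{2/3}$, and hence $Q(T_{k^*}>t)\le C(\rho^2/t)^{1/3}$. Also $Q(Y^*_t>\delta)\le Ct$, because the coefficients are bounded. Outside these three events, $T_{k^*}\le t$ and $r_{k^*}\ge\rho$.
\end{proof}

\paragraph{2.2.5. Separation of twins.}

Form the pair in Proposition \ref{prop:escape} by taking its two solutions independent given $B$. As $y'\to0$, it converges in law under $P$ to the twins. Indeed, let $\Phi,\Psi$ be bounded continuous functionals and put $\hat\Phi(B)=E_P[\Phi(X,Y)\mid B]$. Then
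\[
E_P[\Phi(X,Y)\Psi(X',Y')]=E_P[\hat\Phi(B)\Psi(X',Y')].
\]
Now approximate $\hat\Phi$ in $L^1$ of Wiener measure by bounded continuous functionals and use Lemma \ref{lem:weak}.

The event in Proposition \ref{prop:escape} is open. In view of \eqref{eq:PQ}, the twins therefore satisfy, for $0<\gamma<1$,
\begin{equation}\label{eq:lower}
\limsup_{t\downarrow0}P\Big(\sup_{s\le t}N(Z_s,V_s)<\gamma\sqrt t\Big)\le C\gamma^{1/3}.
\end{equation}
For the twins $Z_0=V_0=0$. Fix $u>0$ and let $\sigma$ be the first time at which $|Z|\ge ut^{m/2}$. From \eqref{eq:diff}, Lemma \ref{lem:occ}(a),(b), the inequalities of Doob and Gronwall, and \eqref{eq:exp}, we obtain as $t\downarrow0$
\[
EV^*_{t\wedge\sigma}\le Cu^{\beta/2}t^{n/2},\qquad EZ^*_{t\wedge\sigma}\le Cu^{\beta/2}t^{m/2}+o(t^{m/2}).
\]
The second bound gives $\limsup_{t\downarrow0}Q(Z^*_t\ge ut^{m/2})\le Cu^{\beta/2-1}$. This tends to zero as $u\to\infty$, which by \eqref{eq:PQ} is the upper estimate in the theorem.

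For the lower estimate let $u\le\gamma^m/2$. If $Z^*_t<ut^{m/2}$ and $\sup_{s\le t}N(Z_s,V_s)\ge\gamma\sqrt t$, then $V^*_{t\wedge\sigma}\ge C^{-1}\gamma^nt^{n/2}$. Hence the first bound, \eqref{eq:PQ} and \eqref{eq:lower} imply
\[
\limsup_{t\downarrow0}P\big(Z^*_t<ut^{m/2}\big)\le C\gamma^{1/3}+C\big(u^{\beta/2}\gamma^{-n}\big)^{1/2}.
\]
Letting $u\to0$ and then $\gamma\to0$ shows that $Z^*_t$ is of exact order $t^{m/2}$. As $Z^*_t$ is nondecreasing, it is almost surely positive for all $t>0$. By uniqueness of the law of $(X,B)$, a strong solution would force the twins to coincide. This proves Theorem \ref{thm:main}.\hfill$\Box$

\subsection{Proof of Theorem \ref{thm:local}}

We first allow the singular point to be reached at a later time.

\begin{lemma}\label{lem:later}
Let $(X,Y,B)$ solve \eqref{eq:sys} under \textup{(A1)}, and let $\tau$ be a stopping time. Suppose that with positive probability $\tau<t$, $X_\tau=0$, and \textup{(A2)}, \textup{(A3)} hold at $(\tau,0,Y_\tau)$. Then $X|_{[0,t]}$ is not a measurable function of $B$.
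\end{lemma}

\begin{proof}
Under a regular conditional law given $\F_\tau$, the process after $\tau$ solves \eqref{eq:sys} from $(\tau,X_\tau,Y_\tau)$. If $X|_{[0,t]}$ were a function of $B$, then under this law $X|_{[\tau,t]}$ would be a function of the increments of $B$ after $\tau$. This contradicts Theorem \ref{thm:main}.
\end{proof}

By Tanaka's formula, \eqref{eq:local} is the system \eqref{eq:sys} with
\[
Y=|X|-L,\qquad h=\sgn,\qquad g=0,\qquad F(t,x,y)=f(t,x,|x|-y).
\]
Condition (A1) holds, and (A2) holds with $\alpha=0$. At the point $(t,0,-\ell)$ we have $c_\pm=-\partial_\ell f_\pm(t,0,\ell)$. Theorem \ref{thm:main} gives the first and the last assertion.

For the second, by continuity there are $\ell_0>0$ and an interval $(t_1,t_2)\subset(0,T)$ such that (A3) holds at $(t,0,-\ell_0)$ for all $t\in(t_1,t_2)$. The law of $X$ is locally equivalent to Wiener measure, so $\tau=\inf\{t:L_t>\ell_0\}$ lies in $(t_1,t_2)$ with positive probability. Lemma \ref{lem:later} concludes the proof.\hfill$\Box$

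\begin{remark}
A hypothesis such as (A3) is needed. Suppose that a bounded drift depends on $L$ only where $|X|\ge1$, or is a step function of $L$ with finitely many steps. Then a strong solution is obtained by applying \cite{Zv} between successive stopping times. Our argument does not cover the exponent $\alpha=\frac12$, for which $K=\infty$.
\end{remark}

\section{The innovations problem}\label{sec:innov}

Let $\nu$ be the law of $\theta$. Given $\theta$, the law of $X|_{[0,t]}$ has density
\[
\Lambda_t(\theta)=\exp\Big(\int_0^tb(s,X_s,\theta)\,\dd X_s-\frac12\int_0^tb(s,X_s,\theta)^2\,\dd s\Big)
\]
with respect to Wiener measure. By Bayes' formula, the conditional law of $\theta$ given $\F^X_t$ has density $\pi_t=\Lambda_t/\int\Lambda_t\,\dd\nu$ with respect to $\nu$.

\begin{proof}[Proof of Theorem \ref{thm:fail}]
In cases (i) and (ii), write $b=a_\theta(x)$ and let $Y_t$ be the logarithm of the conditional odds of $\{\theta=1\}$. Then $(X,Y,B)$ solves \eqref{eq:sys} in the filtration $(\F^X_t)$, with
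\[
h=a_1-a_0,\qquad g=-\tfrac12(a_1^2-a_0^2),\qquad F(x,y)=a_0(x)+h(x)\frac{e^y}{1+e^y}.
\]
Condition (A1) holds.

In case (i), translate a jump point of $h$ to $x=0$. Then (A2) holds with $\alpha=0$, and $c_\pm=h(0\pm)e^y(1+e^y)^{-2}$. These are not both zero, whatever the value of $y$. For every $t>0$, the jump point is hit before time $t$ with positive probability, and Lemma \ref{lem:later} applies.

In case (ii), (A2) holds at the starting point and $c_+=c_->0$. So Theorem \ref{thm:main} applies directly.

In case (iii) let $\tilde X=\int\sgn(X)\,\dd X=\int\theta_s\,\dd s+\tilde W$. Here $\tilde W=\int\sgn(X)\,\dd W$ is a Brownian motion independent of $\theta$. Since
\[
\Lambda_t(\theta)=\exp\Big(\int_0^t\theta_s\,\dd\tilde X_s-\frac12\int_0^t\theta_s^2\,\dd s\Big),
\]
the process $Y_t=E[\theta_t\mid\F^X_t]$ is the Kalman--Bucy filter for the observation $\tilde X$. Its error variance solves $\dot\Sigma=1-\Sigma^2$ with $\Sigma_0=1$, and is therefore constant. Hence
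\[
\dd X=Y\sgn(X)\,\dd t+\dd B,\qquad \dd Y=\sgn(X)\,\dd X-Y\,\dd t .
\]
Theorem \ref{thm:main} applies with $\alpha=0$ and $c_\pm=\pm1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hold}]
We regard $\Lambda$ and $\pi$ as continuous processes in $L^2(\nu)$, whose norm we denote by $\|\cdot\|$. Put $\hat b_t=\int b_2(t,X_t,\theta)\pi_t(\theta)\,\nu(\dd\theta)$. It\^o's formula gives
\[
\dd X_t=\big(b_1(t,X_t)+\hat b_t\big)\,\dd t+\dd B_t,\qquad \dd\pi_t=\pi_t\big(b_2(t,X_t,\cdot)-\hat b_t\big)\,\dd B_t .
\]
It suffices to show that twins $(X,\pi)$ and $(X',\pi')$ coincide.

We use Zvonkin's transformation \cite{Zv,Ve}. On every time interval of a sufficiently small length, depending only on $\|b_1\|_\infty$, there is a function $u$, belonging to $W^{1,2}_{p,\rm loc}$ for all $p<\infty$, such that
\[
\partial_tu+\tfrac12u_{xx}+b_1u_x=0,\qquad \tfrac12\le u_x\le2 .
\]
It\^o's formula holds for $u$ and reads $\dd u(t,X_t)=u_x(t,X_t)(\dd B_t+\hat b_t\,\dd t)$. By induction over such intervals, we may assume that the twins agree at the left endpoint.

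Stop when $X$ or $X'$ leaves $[-R,R]$. Let $H(t,\cdot)$ be the sum of the uncentred maximal functions of $u_{xx}(t,\cdot)1_{[-R,R]}$ and $\chi1_{[-R,R]}$. Then
\begin{gather*}
|u_x(t,X_t)-u_x(t,X'_t)|+\sup_\theta|b_2(t,X_t,\theta)-b_2(t,X'_t,\theta)|\le H(t,X_t)|X_t-X'_t|,\\
|\hat b_t-\hat b'_t|\le C\|\pi_t-\pi'_t\|+H(t,X_t)|X_t-X'_t| .
\end{gather*}
Consequently $D_t=|u(t,X_t)-u(t,X'_t)|^2+\|\pi_t-\pi'_t\|^2$ satisfies $\dd D\le D\,\dd A+\dd M$, where $M$ is a local martingale and
\[
\dd A_t=C\big(1+\|\pi_t\|^2+\|\pi'_t\|^2\big)\big(1+H(t,X_t)^2\big)\,\dd t .
\]
By the maximal inequality, $H$ is the sum of a function in $L^p(\dd t\,\dd x)$ for all $p\in(1,\infty)$ and of a time-independent function in $L^2(\dd x)$. The law of $X$ is locally equivalent to Wiener measure. So $A$ is finite, by the Gaussian density bound for the first summand and the occupation formula for the second.

Thus $e^{-A}D$ is a nonnegative local supermartingale starting from zero, and it vanishes. It remains to let $R\to\infty$.
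\end{proof}

\section{A control problem without an optimal control}\label{sec:control}

\begin{proof}[Proof of Corollary \ref{cor:control}]
Let $\mathcal N$ be a standard normal variable. For $y\ge0$ put
\[
w(t,y,\ell)=E\exp\Big(-\psi\big(\ell+(\sqrt{1-t}\,|\mathcal N|-y)^+\big)\Big).
\]
This is the expectation of $e^{-\psi(\ell+L_{1-t})}$ for a Brownian motion started at $\pm y$. For $t<1$ the function $w$ is smooth up to $y=0$ and solves $w_t+\frac12w_{yy}=0$, with $w_y+w_\ell=0$ at $y=0$. The function
\[
f(t,x,\ell)=\sgn(x)\,\frac{w_y}{w}(t,|x|,\ell)
\]
is bounded and has the form required in Theorem \ref{thm:local}, with $T=1$.

Let $X^u=B+\int u\,\dd s$. The It\^o--Tanaka formula for $-\log w(t,|X^u_t|,L^u_t)$ gives
\[
J(u)=-\log w(0,0,0)+\frac12E\int_0^1\big(u_t-f(t,X^u_t,L^u_t)\big)^2\,\dd t .
\]
The Bou\'e--Dupuis formula \cite{BD} states that, for a bounded Borel functional $\Phi$,
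\[
-\log Ee^{-\Phi(B)}=\inf_uE\Big[\frac12\int_0^1u_s^2\,\dd s+\Phi(X^u)\Big].
\]
Hence $\inf J=-\log w(0,0,0)$, and a minimizer would produce a strong solution of \eqref{eq:local}. This link between attainment and strong solvability is known; see \"Ust\"unel \cite{Us}.

Now $f(t,0+,\ell)=-(w_\ell/w)(t,0,\ell)\to\psi'(\ell)$ as $t\uparrow1$. As $\psi$ is bounded and nonconstant on $[0,\infty)$, its derivative is not constant there. So $\partial_\ell f(t,0+,\ell)\ne0$ for some $t<1$ and $\ell\ge0$, and Theorem \ref{thm:local} excludes a strong solution.
\end{proof}

\appendix
\section{Auxiliary results}

The function $h_0$ satisfies
\begin{equation}\label{eq:env}
|h_0(x)-h_0(x-z)|\le C\zeta(\zeta+|x|)^{\alpha-1}\qquad\text{whenever }|z|\le\zeta .
\end{equation}
For $|x|\le2\zeta$ this is immediate, and otherwise it follows from the mean value theorem. Thus $\Delta\le Ce_\zeta(X)$ as long as $|Z|\le\zeta$, where $e_\zeta(x)=\zeta+\zeta(\zeta+|x|)^{\alpha-1}$.

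\begin{lemma}\label{lem:occ}
Let $X$ be a Brownian motion with any starting point, and let $\tau_0$ be its first zero. For $\zeta\le\frac12$ and $t\le1$:
\begin{itemize}
\item[(a)] $E\int_0^te_\zeta(X_s)\,\dd s\le C\zeta\sqrt t\log(1/\zeta)$;
\item[(b)] $E\int_0^te_\zeta(X_s)^2\,\dd s\le C\zeta^\beta\sqrt t$;
\item[(c)] $E\int_0^{1\wedge\tau_0}e_\zeta(X_s)^2\,\dd s\le C\zeta^2\log(1/\zeta)$.
\end{itemize}
\end{lemma}

\begin{proof}
For $|x|>1$ we have $e_\zeta\le2\zeta$. For $|x|\le1$, use that the expected occupation density at $x$ is at most $\sqrt t$ up to time $t$, and at most $2|x|$ up to time $\tau_0$. The three bounds follow by integrating $e_\zeta$, $e_\zeta^2$ and $|x|e_\zeta^2$ over $[-1,1]$.
\end{proof}

\begin{lemma}\label{lem:avg}
Let $x^j$ be Brownian motions started at zero, with local times $\ell^j$ at zero. Let $z^j$ be uniformly bounded continuous processes that are tight in $C[0,1]$, and let $\varepsilon_j\downarrow0$. Put
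\[
A^j_t=\int_0^t\varepsilon_j^{-1}\Gamma(x^j_s/\varepsilon_j,z^j_s)\,\dd s .
\]
Then $E|A^j_t-A^j_{t'}|^4\le C|t-t'|^2$, and $A^j_t-K\int_0^t|z^j_s|^\beta\,\dd\ell^j_s\to0$ in probability, uniformly in $t\le1$.
\end{lemma}

\begin{proof}
We drop the index $j$ and write $\ell^y_t$ for the local time at level $y$. By \eqref{eq:env}, for bounded $z$ the function $\Gamma(u,z)$ is dominated by the integrable function $\bar\Gamma(u)=C(1+|u|)^{2\alpha-2}$. For $|\gamma|\le\bar\Gamma$, the occupation formula gives
\begin{equation}\label{eq:occf}
\int_{t'}^t\varepsilon^{-1}\gamma(x_s/\varepsilon)\,\dd s=\int_\R\gamma(u)\big(\ell^{\varepsilon u}_t-\ell^{\varepsilon u}_{t'}\big)\,\dd u .
\end{equation}
Taking $\gamma=\bar\Gamma$ and using $\|\ell^y_t-\ell^y_{t'}\|_{L^4}\le C|t-t'|^{1/2}$ yields the moment bound.

The right side of \eqref{eq:occf} differs from $(\ell_t-\ell_{t'})\int\gamma$ by at most
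\[
2\int_\R\bar\Gamma(u)\sup_{s\le1}|\ell^{\varepsilon u}_s-\ell^0_s|\,\dd u .
\]
This bound does not depend on $\gamma,t,t'$, and it tends to zero in probability by joint continuity of local time.

Fix $\eta\in(0,1)$. By tightness there is a finite partition $(t_k)$ of $[0,1]$ such that, with probability at least $1-\eta$, the process $z$ oscillates by at most $\eta$ on each of its intervals. On $[t_k,t_{k+1}]$, bound $\Gamma(u,z_s)$ from above and below by the supremum and the infimum of $\Gamma(u,z')$ over $|z'-z_{t_k}|\le\eta$. Apply \eqref{eq:occf} to these two functions. Their integrals in $u$ differ from $K|z_{t_k}|^\beta$ by an amount that tends to zero with $\eta$, uniformly for bounded $z_{t_k}$. For $\alpha>0$ this follows from uniform continuity and domination. For $\alpha=0$ it is clear, since $\Gamma(\cdot,z)$ is then $4\kappa^2$ times the indicator of the interval between $0$ and $z$.

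Summing over $k$, and letting $j\to\infty$ and then $\eta\to0$, proves the convergence.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AM} D. F. Allinger and S. K. Mitter. New results on the innovations problem for non-linear filtering. \emph{Stochastics} 4 (1981), 339--348.
\bibitem{Ba} M. T. Barlow. One-dimensional stochastic differential equations with no strong solution. \emph{J. London Math. Soc.} 26 (1982), 335--347.
\bibitem{Be} V. E. Bene\v{s}. Nonexistence of strong nonanticipating solutions to stochastic DEs: implications for functional DEs, filtering, and control. \emph{Stochastic Process. Appl.} 5 (1977), 243--263.
\bibitem{BD} M. Bou\'e and P. Dupuis. A variational representation for certain functionals of Brownian motion. \emph{Ann. Probab.} 26 (1998), 1641--1659.
\bibitem{FK} P. A. Frost and T. Kailath. An innovations approach to least-squares estimation, Part III. \emph{IEEE Trans. Automat. Control} 16 (1971), 217--226.
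\bibitem{FKK} M. Fujisaki, G. Kallianpur and H. Kunita. Stochastic differential equations for the non linear filtering problem. \emph{Osaka J. Math.} 9 (1972), 19--40.
\bibitem{GL} A. Gomez, J. J. Lee, C. Mueller, E. Neuman and M. Salins. On uniqueness and blowup properties for a class of second order SDEs. \emph{Electron. J. Probab.} 22 (2017).
\bibitem{HR} E. Hess-Childs and K. Rowan. Sharp pathwise nonuniqueness for additive SDEs. arXiv:2604.23883, 2026.
\bibitem{He} A. J. Heunis. The innovations problem. In \emph{The Oxford Handbook of Nonlinear Filtering}. Oxford University Press, 2011.
\bibitem{HL} A. J. Heunis and V. M. Lucic. On the innovations conjecture of nonlinear filtering with dependent data. \emph{Electron. J. Probab.} 13 (2008).
\bibitem{KS} I. Karatzas and S. E. Shreve. \emph{Brownian Motion and Stochastic Calculus}, 2nd edition. Springer, 1991.
\bibitem{Kn} F. B. Knight. On the path of an inert object impinged on one side by a Brownian particle. \emph{Probab. Theory Related Fields} 121 (2001), 577--598.
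\bibitem{Kr} N. V. Krylov. On the equivalence of $\sigma$-algebras in the filtering problem of diffusion processes. \emph{Theory Probab. Appl.} 24 (1979).
\bibitem{LR} Y. Le Jan and O. Raimond. Integration of Brownian vector fields. \emph{Ann. Probab.} 30 (2002), 826--873.
\bibitem{MT} O. Menoukeu-Pamen and L. Tangpi. Strong solutions of some one-dimensional SDEs with random and unbounded drifts. \emph{SIAM J. Math. Anal.} 51 (2019); arXiv:1810.01314.
\bibitem{RY} D. Revuz and M. Yor. \emph{Continuous Martingales and Brownian Motion}, 3rd edition. Springer, 1999.
\bibitem{Ts} B. S. Tsirelson. An example of a stochastic differential equation having no strong solution. \emph{Theory Probab. Appl.} 20 (1975), 416--418.
\bibitem{Us} A. S. \"Ust\"unel. Variational calculation of Laplace transforms via entropy on Wiener space and applications. \emph{J. Funct. Anal.} 267 (2014), 3058--3083.
\bibitem{Ve} A. Yu. Veretennikov. On strong solutions and explicit formulas for solutions of stochastic integral equations. \emph{Math. USSR-Sb.} 39 (1981), 387--403.
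\bibitem{Wh} D. White. Processes with inert drift. \emph{Electron. J. Probab.} 12 (2007), 1509--1546.
\bibitem{YW} T. Yamada and S. Watanabe. On the uniqueness of solutions of stochastic differential equations. \emph{J. Math. Kyoto Univ.} 11 (1971), 155--167.
\bibitem{Zv} A. K. Zvonkin. A transformation of the phase space of a diffusion process that removes the drift. \emph{Math. USSR-Sb.} 22 (1974), 129--149.
\end{thebibliography}

\end{document}
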